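\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\tHam}{\widetilde{\operatorname{Ham}}}
\newcommand{\bHam}{\overline{\operatorname{Ham}}}
\newcommand{\Hameo}{\operatorname{Hameo}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{Hameomorphism groups of surfaces via twisted one-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mak and Trifa proved that the group of hameomorphisms of a closed surface is not simple and that, on a surface with boundary, the Calabi homomorphism on hameomorphisms has a non-simple kernel and extends to all Hamiltonian homeomorphisms. Their proof rests on a K\"unneth formula in Heegaard Floer homology. We give a short proof of these results. The extension theorem is reduced to a commutator argument. For non-simplicity we construct, in every genus, $C^0$-continuous quasimorphisms whose defects tend to zero. They come from the action of Hamiltonian isotopies on closed one-forms with values in a prequantum line bundle, and the Riemann--Roch theorem takes the place of Floer theory.
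\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(\Sigma,\omega)$ be a compact connected surface with an area form; its boundary may be empty. The $C^0$ closure $\bHam(\Sigma)$ of its group of Hamiltonian diffeomorphisms is the kernel of Fathi's mass-flow homomorphism, and Fathi asked whether this group is simple \cite{Fa80}. The answer is negative, by \cite{CGHS} for the disk and by \cite{CGHMSS1} in general. One proper normal subgroup is the group $\Hameo(\Sigma)$ of hameomorphisms introduced by Oh and M\"uller \cite{OM}. When $\partial\Sigma\neq\emptyset$, it carries a Calabi homomorphism $\Cal$ (see Section \ref{ss:subgroups}).

The next questions are whether $\Hameo(\Sigma)$ or $\Ker(\Cal)$ is simple, and whether $\Cal$ extends further. They were settled for all surfaces by Mak and Trifa \cite{MT}. Our aim is to prove their theorems by classical means.

\subsection{Link spectral invariants and known proofs}

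The disk and the sphere were treated by Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS2}. They use the link spectral invariants of \cite{CGHMSS1}, which are defined by Lagrangian Floer homology in symmetric products. On the sphere, a link with $k$ components gives a quasimorphism with defect $O(1/k)$.

In positive genus the link invariants of \cite{MT} are not quasimorphisms. Mak and Trifa show that they become quasimorphisms when restricted to maps supported in a suitable disk. This requires a K\"unneth formula for connected sums, proved by neck stretching and gluing of holomorphic curves. They conclude by fragmentation and by asymptotic estimates for a twist with unbounded Hamiltonian.

More recently, Edtmair and Seyfaddini \cite{ES} showed that an area- and orientation-preserving embedding of connected open surfaces induces an isomorphism between the abelianizations of their groups $\bHam$. This lets one transfer results from the disk to other surfaces with boundary. The Floer-theoretic quasimorphisms are still needed for the disk.

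\subsection{Main results}

We prove the three main theorems of \cite{MT}, with no restriction on the genus.

\begin{theorem}\label{thm:extension}
If $\partial\Sigma\ne\emptyset$, then $\Cal:\Hameo(\Sigma)\to\R$ is the restriction of a homomorphism $\bHam(\Sigma)\to\R$.
\end{theorem}

\begin{theorem}\label{thm:kernel}
If $\partial\Sigma\ne\emptyset$, then the kernel of $\Cal:\Hameo(\Sigma)\to\R$ is neither perfect nor simple.
\end{theorem}

\begin{theorem}\label{thm:closed}
If $\Sigma$ is closed, then $\Hameo(\Sigma)$ is neither perfect nor simple.
\end{theorem}

Theorem \ref{thm:extension} turns out to need no quasimorphisms. The other two are deduced from the following statement. By a \emph{full disk} in a closed surface of area $1$ we mean an open subset $D$, identified symplectically with the round open disk of area $1$. We write $a=\pi r^2:D\to[0,1)$ for its area coordinate.

\begin{theorem}\label{thm:qm}
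Let $S$ be a closed connected surface of genus $g$ and area $1$, and let $z_0\in S$. There are a full disk centered at $z_0$ and $C^0$-continuous homogeneous quasimorphisms $\mu_k:\bHam(S)\to\R$, $k\geqslant2$, of defect at most $2/k$, with the following property. Let $h:[0,1)\to\R$ be smooth, supported in $[0,\frac12]$, and constant on each interval $|a-\frac j{2k}|<\frac1{10k}$, $j=1,\dots,2k-1$. Then
\begin{equation}\label{eq:formula}
\mu_k(\phi^1_{h\circ a})=\frac1{2k+g-1}\sum_{j=1}^{2k-1}h\Big(\frac j{2k}\Big)-\frac1{k+g-1}\sum_{j=1}^{k-1}h\Big(\frac jk\Big).
\end{equation}
\end{theorem}

The construction is as follows. Let $E\to S$ be a Hermitian line bundle with a unitary connection $\nabla$ of curvature $-2\pi i\omega$, and let $E^k$ be its $k$-th tensor power. Smooth one-forms with values in $E^k$ carry the indefinite Hermitian form
\[
Q(\alpha,\beta)=i\int_S\alpha\wedge\bar\beta ,
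\]
where the values are paired using the metric of $E^k$. We abbreviate $Q(\alpha,\alpha)$ to $Q(\alpha)$. Hamiltonian isotopies act on the space of closed forms
\[
Z_k=\{\alpha\in\Omega^1(S;E^k): d^\nabla\alpha=0\}
\]
and preserve $Q$. This space is infinite-dimensional, but it has few positive directions.

\begin{theorem}\label{thm:index}
For $k\geqslant1$, every subspace of $Z_k$ on which $Q$ is positive definite has dimension at most $k+g-1$.
\end{theorem}

On the other hand, every neighborhood of a circle with trivial holonomy supports a closed form with $Q>0$. A link of $k+g-1$ such circles therefore gives a maximal positive subspace. We compress the action to this subspace and count how far its determinant turns. Linear algebra shows that the result is a quasimorphism, and its value is explicit when the Hamiltonian is locally constant near the link.

The statements of Theorems \ref{thm:extension} and \ref{thm:kernel} presuppose that $\Cal$ is well defined on $\Hameo(\Sigma)$. Like \cite{MT}, we take this from \cite{CGHMSS1}, where it is proved with Floer theory. Nothing else below depends on Floer theory or on pseudo-holomorphic curves. In particular Theorems \ref{thm:closed} and \ref{thm:qm} are independent of both, and so is the proof of the non-simplicity of $\bHam(\Sigma)$ that we obtain on the way. We use no result of \cite{MT}, \cite{CGHMSS2} or \cite{ES}. The K\"unneth formula and the local quasimorphism property of \cite{MT} are bypassed, not reproved.

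Several ideas are borrowed. The argument of a compressed determinant is the classical quasimorphism on the universal cover of $U(p,q)$; see \cite{GW} and \cite{BG}. The space $Z_k$ was suggested by the work of Gambaudo and Ghys on braid signatures and the Burau representation \cite{GG04,GG05}: we replace a flat bundle on a punctured surface by a bundle with evenly spread curvature. Other quasimorphisms defined without Floer theory, and their relation to prequantization, appear in \cite{Py,She,Cha}. Our links consist of parallel circles, as in \cite{PS}, and of $g$ non-separating circles, as in \cite{MT}. Formula \eqref{eq:formula} is modeled on the Lagrangian control property of \cite{PS,CGHMSS1}, and subtracting two invariants to gain $C^0$-continuity follows \cite{CGHMSS1}. That continuous quasimorphisms at arbitrarily small scales obstruct simplicity was observed in \cite[Section 5.1]{EPP}, following work of Le Roux. Testing their growth on an infinite twist is the strategy of \cite{CGHMSS2}.

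\subsection*{Structure of the paper}
Section \ref{s:pre} fixes notation and states the results that we quote. Theorem \ref{thm:qm} is derived from Theorem \ref{thm:index} in Section \ref{s:construction}. Theorems \ref{thm:extension}, \ref{thm:kernel} and \ref{thm:closed} are proved in Section \ref{s:proofs}. The proof of Theorem \ref{thm:index} occupies Section \ref{s:index}.

\section{Preliminaries}\label{s:pre}

\subsection{Hamiltonian homeomorphisms and hameomorphisms}\label{ss:subgroups}

A Hamiltonian is a smooth function $H:[0,1]\times\Sigma\to\R$ that vanishes near $\partial\Sigma$. Its flow $\phi_H^t$ is generated by the vector field with $\iota_{X_{H_t}}\omega=dH_t$, and the time-one maps form the group $\Ham(\Sigma)$. The product $\phi_H^t\phi_K^t$ is generated by $(H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1}$. The Hofer norm is $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$. The group $\bHam(\Sigma)$ consists of the homeomorphisms that are the identity near $\partial\Sigma$ and are uniform limits of elements of $\Ham(\Sigma)$.

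\begin{definition}\label{d:hameo}
An element $\varphi\in\bHam(\Sigma)$ is a \textbf{hameomorphism} if there are Hamiltonians $H_i$, supported in a common compact subset of the interior of $\Sigma$, such that:
\begin{itemize}
\item $(H_i)$ is Cauchy for the Hofer norm;
\item $\phi^t_{H_i}$ converges in the $C^0$ sense, uniformly in $t$, to an isotopy $\psi^t$ in $\bHam(\Sigma)$ with $\psi^1=\varphi$.
\end{itemize}
\end{definition}

Hameomorphisms form a group \cite{OM}. If $\partial\Sigma\neq\emptyset$, the Calabi homomorphism on this group is given by
\[
\Cal(\varphi)=\lim_{i\to\infty}\int_0^1\!\!\int_\Sigma H_i\,\omega\,dt ,
\]
which is independent of the sequence $(H_i)$ by \cite[Theorem 1.4]{CGHMSS1}.

The next statement combines Fathi's fragmentation theorem \cite[Section 6]{Fa80} with the smoothing theorem for area-preserving homeomorphisms \cite{Oh,Sik}. It is used only for Theorem \ref{thm:extension}.

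\begin{prop}\label{p:frag}
Cover the interior of $\Sigma$ by open disks whose closures lie in the interior. Then $\bHam(\Sigma)$ is generated by those of its elements that have compact support in one of the disks. Each of these is a uniform limit of Hamiltonian diffeomorphisms supported in the same disk.
\end{prop}

\subsection{Quasimorphisms}\label{ss:qm}

A real function $c$ on a group is a \emph{quasimorphism} of defect at most $\delta$ if $|c(xy)-c(x)-c(y)|\leqslant\delta$ for all $x,y$. Its \emph{homogenization} $\mu(x)=\lim_{n\to\infty} c(x^n)/n$ satisfies $|\mu-c|\leqslant\delta$, so it has defect at most $4\delta$. It is \emph{homogeneous}, meaning that $\mu(x^n)=n\mu(x)$ for $n\in\Z$. A homogeneous quasimorphism is invariant under conjugation, additive on commuting elements, and zero on elements of finite order.

Let $S$ be a closed connected surface with an area form. The kernel of the universal covering $\tHam(S)\to\Ham(S)$ is central and has order at most $2$ \cite[Section 7.2]{Pol}. Hence every homogeneous quasimorphism on $\tHam(S)$ descends to $\Ham(S)$. To pass to homeomorphisms we use the following criterion, whose proof is a fragmentation argument.

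\begin{prop}[Entov--Polterovich--Py {\cite[Theorem 1.7 and Proposition 1.4]{EPP}}]\label{p:EPP}
Let $\mu$ be a homogeneous quasimorphism on $\Ham(S)$ and let $\epsilon>0$. Suppose that $\mu$ vanishes on $\Ham(B)$ for every smoothly embedded closed disk $B\subset S$ of area less than $\epsilon$. Then $\mu$ extends to a $C^0$-continuous homogeneous quasimorphism on $\bHam(S)$.
\end{prop}

By continuity, the extension has the same defect.

\subsection{Prequantization}\label{ss:preq}

Suppose that $S$ has area $1$, so that a bundle $(E,\nabla)$ as in the introduction exists. We recall how Hamiltonian flows lift to it \cite{Kos}. Let $\partial_\theta$ be the vector field on $E$ that generates multiplication by $e^{i\theta}$, and let $\hat\phi^t_H$ be the flow of
\[
X_{H_t}^{\mathrm{hor}}+2\pi H_t\,\partial_\theta ,
\]
where the first term is the horizontal lift of $X_{H_t}$. This is a path of unitary automorphisms of $E$ covering $\phi^t_H$. It preserves $\nabla$ by Cartan's formula, because the connection form $\vartheta$ on the unit circle bundle satisfies $\vartheta(\partial_\theta)=1$ and $d\vartheta=-2\pi\omega$. A vector field $Y$ preserving $\vartheta$ is determined by the function $\vartheta(Y)$, which gives $\hat\phi^t_{H\#K}=\hat\phi^t_H\hat\phi^t_K$.

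Push-forward by $\hat\phi^t_H$ acts on $\Omega^1(S;E^k)$ and preserves both $Z_k$ and $Q$. Denote by $u^t_H$ its restriction to $Z_k$. We need three facts.
\begin{enumerate}
\item[(P1)] $u^t_{H\#K}=u^t_Hu^t_K$.
\item[(P2)] If $H$ equals a constant $b$ on $[0,1]\times U$, with $U$ open, and $\alpha\in Z_k$ is supported in $U$, then $u^t_H\alpha=e^{2\pi ikbt}\alpha$.
\item[(P3)] If $\phi^1_H=\phi^1_K$, then $\hat\phi^1_H=\zeta\hat\phi^1_K$ for a constant $\zeta\in U(1)$, and so $u^1_H=\zeta^ku^1_K$ on $Z_k$ for every $k$.
\end{enumerate}
The first two follow from the construction. The third holds because an automorphism of $E$ that covers the identity and preserves $\nabla$ is multiplication by a constant.

\section{Construction of the quasimorphisms}\label{s:construction}

Let $S$, $g$ and $z_0$ be as in Theorem \ref{thm:qm}. Choose standard curves $\gamma_1,\gamma_1',\dots,\gamma_g,\gamma_g'$ on $S$, so that $\gamma_i$ crosses $\gamma_i'$ once and there are no other intersections. Remove them, together with $g-1$ disjoint arcs connecting the $g$ pairs; if $g=0$, remove a point instead. What remains is an open disk $D$ of area $1$. By the non-compact version of Moser's theorem \cite{GS}, it is symplectomorphic to the round disk of area $1$. After moving the whole picture by a Hamiltonian diffeomorphism, $D$ is a full disk centered at $z_0$.

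The curves $\gamma_1,\dots,\gamma_g$ are independent in $H_1(S;\R)$. Adding a closed imaginary one-form to $\nabla$, we may therefore assume that $E$ has trivial holonomy along each $\gamma_i$.

Fix $k\geqslant2$ and put $p=k+g-1$. Let $L_1,\dots,L_p$ be the circles
\[
\{a=1/k\},\ \dots,\ \{a=(k-1)/k\},\ \gamma_1,\ \dots,\ \gamma_g .
\]
The bundle $E^k$ has trivial holonomy along all of them, since the first $k-1$ bound disks with area in $\frac1k\Z$. Choose pairwise disjoint open neighborhoods $U_j\supset L_j$ as follows. For $j<k$ take $U_j=\{|a-\frac jk|<\frac1{10k}\}$. For $j\geqslant k$ take $U_j$ disjoint from the compact disk $\{a\leqslant1-\frac1{2k}\}$. We call the $U_j$ the \emph{neighborhoods of level $k$}.

\begin{lemma}\label{l:positive}
For each $j$ there is a form $\alpha_j\in Z_k$, supported in $U_j$, with $Q(\alpha_j)=1$.
\end{lemma}

\begin{proof}
Take coordinates $(x,y)\in(-\epsilon,\epsilon)\times\R/\Z$ on an annulus in $U_j$, with $L_j=\{x=0\}$ and $\omega=dx\wedge dy$. Trivialize $E^k$ by choosing a parallel unit section along $L_j$ and transporting it in the $x$ direction. In this trivialization $\nabla=d-2\pi ikx\,dy$.

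Let $f(x)\geqslant0$ be a smooth function with compact support in $(-\epsilon,\epsilon)$, equal to $1$ near $0$, such that $xf'(x)\leqslant0$. The form
\[
\alpha=\frac{if'(x)}{2\pi kx}\,dx+f(x)\,dy
\]
is smooth, and
\[
d^\nabla\alpha=f'\,dx\wedge dy+f'\,dy\wedge dx=0,\qquad
i\,\alpha\wedge\bar\alpha=-\frac{ff'}{\pi kx}\,dx\wedge dy .
\]
The last expression is non-negative and not identically zero. So $Q(\alpha)>0$, and we rescale.
\end{proof}

Let $W\subset Z_k$ be the span of $\alpha_1,\dots,\alpha_p$. These forms have disjoint supports, so they are orthonormal for $Q$. Hence $Z_k=W\oplus W^\perp$; let $\Pi$ be the projection onto $W$. By Theorem \ref{thm:index}, $W$ cannot be enlarged to a bigger positive definite subspace, so $Q\leqslant0$ on $W^\perp$. It follows that, for every linear map $u:Z_k\to Z_k$ preserving $Q$,
\begin{equation}\label{eq:key}
\Pi uz=0\quad\Longrightarrow\quad Q(z)\leqslant0 .
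\end{equation}
Define $A(u)=\Pi u|_W:W\to W$.

\begin{lemma}\label{l:linear}
Let $u,v:Z_k\to Z_k$ be linear maps preserving $Q$. Then $A(u)$ and $A(v)$ are invertible, and every eigenvalue of $A(u)^{-1}A(uv)A(v)^{-1}$ has positive real part.
\end{lemma}

\begin{proof}
Since $Q$ is positive definite on $W$, invertibility follows from \eqref{eq:key}. Let $x\in W$ be an eigenvector with eigenvalue $\lambda$, and put $z=vA(v)^{-1}x$. Then
\[
Q(z)>0,\qquad \Pi z=x,\qquad \Pi uz=A(uv)A(v)^{-1}x=\lambda\,\Pi ux .
\]
Applying \eqref{eq:key} to $z-\lambda x$, and using $Q(z,x)=Q(x)$, we get
\[
0\geqslant Q(z-\lambda x)=Q(z)+\big(|\lambda|^2-2\re\lambda\big)Q(x).
\]
This forces $\re\lambda>0$.
\end{proof}

\begin{definition}
For a Hamiltonian $H$ on $S$, let $\theta_H(t)$ be the continuous argument of $\det A(u^t_H)$ with $\theta_H(0)=0$. We set
\[
c_k(H)=\frac{\theta_H(1)}{2\pi kp}.
\]
\end{definition}

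This makes sense because $A(u^t_H)$ is invertible and its entries $Q(u^t_H\alpha_j,\alpha_l)$ are smooth in $t$. They also depend smoothly on any parameter on which $H$ depends smoothly.

\begin{prop}\label{p:properties}
The functions $c_k$ have the following properties.
\begin{itemize}
\item (quasimorphism) $|c_k(H\#K)-c_k(H)-c_k(K)|\leqslant\frac1{4k}$.
\item (Lagrangian control) If $H$ equals a constant $b_j$ on $[0,1]\times U_j$ for each $j$, then $c_k(H)=\frac1p\sum_{j=1}^pb_j$.
\item (homotopy invariance) The difference $c_{2k}(H)-c_k(H)$ depends only on the class of the path $\phi^t_H$ in $\tHam(S)$.
\end{itemize}
\end{prop}

\begin{proof}
By (P1), $\theta_{H\#K}-\theta_H-\theta_K$ is the continuous argument, vanishing at $t=0$, of the determinant of
\[
M_t=A(u^t_H)^{-1}A(u^t_Hu^t_K)A(u^t_K)^{-1}.
\]
By Lemma \ref{l:linear}, each of the $p$ eigenvalues of $M_t$ has an argument in $(-\frac\pi2,\frac\pi2)$. The sum of these arguments is continuous in $t$ and vanishes at $t=0$, so it equals $\theta_{H\#K}-\theta_H-\theta_K$. Its absolute value is at most $p\pi/2$, which proves the first property.

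In the situation of the second property, (P2) shows that $A(u^t_H)$ is diagonal with entries $e^{2\pi ikb_jt}$. Hence $\theta_H(1)=2\pi k\sum_j b_j$.

For the third, suppose that $H^0$ and $H^1$ define the same element of $\tHam(S)$. They are then joined by a smooth family of Hamiltonians $H^s$ with a common time-one map. By (P3), $\hat\phi^1_{H^s}=e^{2\pi i\tau(s)}\hat\phi^1_{H^0}$ for a continuous real function $\tau$ with $\tau(0)=0$, and
\[
\det A(u^1_{H^s})=e^{2\pi ikp\,\tau(s)}\det A(u^1_{H^0}).
\]
The function $(s,t)\mapsto\det A(u^t_{H^s})$ is continuous and nowhere zero, so $\theta_{H^s}(1)$ is continuous in $s$. Therefore $c_k(H^1)-c_k(H^0)=\tau(1)$. This number does not depend on $k$, so it cancels in $c_{2k}-c_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qm}]
By Proposition \ref{p:properties}, $c_{2k}-c_k$ is a quasimorphism on $\tHam(S)$ of defect at most $\frac3{8k}$. Its homogenization has defect at most $2/k$. By Section \ref{ss:qm} it descends to $\Ham(S)$, where we call it $\mu_k$.

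Suppose that $H$ is constant, independently of time, on each neighborhood of level $k$ or $2k$. Its flow fixes these sets pointwise, so the $n$-fold composition $H\#\cdots\#H$ equals $nH$ on them. By Lagrangian control, homogenization has no effect:
\begin{equation}\label{eq:control}
\mu_k(\phi^1_H)=c_{2k}(H)-c_k(H).
\end{equation}
This applies to $H=h\circ a$ with $h$ as in the theorem. Since $h\circ a$ vanishes on the neighborhoods of the $\gamma_i$, Lagrangian control turns \eqref{eq:control} into \eqref{eq:formula}.

Equation \eqref{eq:control} also shows that $\mu_k(\phi^1_H)=0$ whenever $H$ is supported in $\{a<\frac1{4k}\}$, because this disk misses all the neighborhoods of levels $k$ and $2k$. Two smoothly embedded closed disks of equal area in $S$ differ by a Hamiltonian diffeomorphism (see \cite[Section 3.2]{EPP}). By conjugation invariance, $\mu_k$ therefore vanishes on $\Ham(B)$ for every disk $B$ of area less than $\frac1{4k}$. Proposition \ref{p:EPP} now extends $\mu_k$ continuously to $\bHam(S)$.
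\end{proof}

\section{Extension of the Calabi homomorphism and non-simplicity}\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:extension}}

Write $G=\bHam(\Sigma)$ and let $N\subset\Hameo(\Sigma)$ be the kernel of $\Cal$. For the disk, the following inclusion is recorded in the introduction of \cite{CGHMSS2}. The second half of its proof is the standard displacement argument for transformation groups (cf.\ \cite{Eps,Fa80}).

\begin{lemma}\label{l:commutator}
$[G,G]\subset N$.
\end{lemma}

\begin{proof}
We first show that $N$ is normal in $G$. By Proposition \ref{p:frag}, it is enough to conjugate by an element $f=\lim f_i$, where the $f_i\in\Ham(\Sigma)$ are supported in a fixed compact subset of the interior. Let $\varphi\in N$, with $H_i$ and $\psi^t$ as in Definition \ref{d:hameo}, and put $K_i=H_i\circ f_i^{-1}$. The $K_i$ are supported in a common compact subset of the interior, and their flows $f_i\phi^t_{H_i}f_i^{-1}$ converge uniformly to $f\psi^tf^{-1}$. For every $m$,
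\[
\|K_i-K_j\|\leqslant\|H_i-H_m\|+\|H_m\circ f_i^{-1}-H_m\circ f_j^{-1}\|+\|H_m-H_j\| .
\]
The outer terms are small when $i,j,m$ are large. For fixed $m$, the middle term tends to $0$ as $i,j\to\infty$, by uniform continuity of $H_m$. So $(K_i)$ is Cauchy. Since $K_i$ and $H_i$ have the same integral, $f\varphi f^{-1}\in N$.

We now show that $G/N$ is abelian. Every interior point is moved by the time-one map of some Hamiltonian with zero integral. So it has a neighborhood $V$ such that $\nu(V)\cap V=\emptyset$ for some $\nu\in N$. Taking a star refinement, we obtain a cover by disks as in Proposition \ref{p:frag} such that any two disks that meet lie in one such $V$. Let $f$ and $f'$ be two of the corresponding generators of $G$. If their disks are disjoint, they commute. Otherwise $\nu f\nu^{-1}$ and $f'$ have disjoint supports for some $\nu\in N$, so $f$ and $f'$ commute modulo $N$.
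\end{proof}

By the lemma, $\Cal$ descends to the subgroup $\Hameo(\Sigma)/[G,G]$ of the abelian group $G/[G,G]$. Since $\R$ is divisible, a real-valued homomorphism on a subgroup of an abelian group extends to the whole group, by Zorn's lemma. Composing such an extension with $G\to G/[G,G]$ proves Theorem \ref{thm:extension}.

\subsection{Proof of Theorems \ref{thm:kernel} and \ref{thm:closed}}

If $\Sigma$ is closed, let $S=\Sigma$. Otherwise, obtain $S$ by capping the boundary components with disks and extending $\omega$. Rescaling $\omega$ does not change the groups in question, so we assume that $S$ has area $1$. Extension by the identity embeds $\bHam(\Sigma)$ in $\bHam(S)$. We apply Theorem \ref{thm:qm} with $z_0$ in the interior of $\Sigma$.

Each $k\mu_k$ has defect at most $2$. Hence
\[
\Phi:\bHam(\Sigma)\longrightarrow\frac{\{\text{real sequences}\}}{\{\text{bounded sequences}\}},\qquad
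\varphi\longmapsto\big(k\mu_k(\varphi)\big)_{k\geqslant2},
\]
is a homomorphism to an abelian group.

\begin{prop}\label{p:twist}
There is $T\in\Hameo(\Sigma)$ with $\Phi(T)\neq0$, and with $\Cal(T)=0$ if $\partial\Sigma\neq\emptyset$.
\end{prop}

\begin{proof}
Fix a smooth $1$-periodic function $w:\R\to\R$ with mean zero, equal to $0$ on $[-\frac1{10},\frac1{10}]$ and to $1$ on $[\frac4{10},\frac6{10}]$. Choose an integer $k_0\geqslant2$ such that $\{a\leqslant1/k_0\}$ lies in the interior of $\Sigma$, and then integers $k_n>4(n^2+1)k_{n-1}$ for $n\geqslant1$. Define
\[
h_n(a)=\begin{cases}\frac1n\,w(k_na)&\text{if }1\leqslant k_na\leqslant n^2+1,\\[2pt] 0&\text{otherwise,}\end{cases}
\qquad H_n=h_n\circ a,\qquad T_n=\phi^1_{H_n}.
\]
The function $H_n$ is smooth, has integral zero, and is supported in the annulus $\{\frac1{k_n}\leqslant a<\frac1{4k_{n-1}}\}$. These annuli are pairwise disjoint, so the $T_n$ commute.

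Formula \eqref{eq:formula} with $k=k_n$ applies to $h_m$ for every $m\geqslant n$. The value $h_n(\frac j{2k_n})$ is $\frac1n$ for $n^2$ odd integers $j$, and is $0$ for all other $j$. For $m>n$, the function $h_m$ vanishes on $[\frac1{4k_n},1)$. Hence
\begin{equation}\label{eq:values}
\mu_{k_n}(T_n)=\frac n{2k_n+g-1},\qquad \mu_{k_n}(T_m)=0\quad\text{for }m>n .
\end{equation}
Choose signs $\epsilon_n=\pm1$ inductively so that $\epsilon_n\sum_{l<n}\epsilon_l\,\mu_{k_n}(T_l)\geqslant0$, and put $K_m=\sum_{l\leqslant m}\epsilon_lH_l$. Since $\mu_{k_n}$ is additive on commuting elements, \eqref{eq:values} gives
\begin{equation}\label{eq:lower}
\epsilon_n\,\mu_{k_n}(\phi^1_{K_m})\geqslant\frac n{2k_n+g-1}\qquad\text{for all }m\geqslant n .
\end{equation}

For $m>l$ we have $\|K_m-K_l\|\leqslant\frac2l\max|w|$, so $(K_m)$ is Cauchy. The flows of $K_m$ and $K_l$ preserve the disk $\{a\leqslant1/k_l\}$ and agree outside it. These disks shrink to $z_0$, so the maps $\phi^t_{K_m}$ and their inverses converge uniformly on $[0,1]\times\Sigma$. Thus $T=\lim_m\phi^1_{K_m}$ is a hameomorphism. If $\partial\Sigma\ne\emptyset$, then $\Cal(T)=0$, because every $K_m$ has integral zero.

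Finally, \eqref{eq:lower} and the continuity of $\mu_{k_n}$ give
\[
|k_n\mu_{k_n}(T)|\geqslant\frac{nk_n}{2k_n+g-1}\xrightarrow[n\to\infty]{}\infty ,
\]
so $\Phi(T)\neq0$.
\end{proof}

Let $\Gamma$ be $\Hameo(\Sigma)$ if $\Sigma$ is closed, and $\Ker(\Cal)\subset\Hameo(\Sigma)$ otherwise. Then $T\in\Gamma$, while $\Phi$ vanishes on $[\Gamma,\Gamma]$. So $[\Gamma,\Gamma]$ is a proper normal subgroup of $\Gamma$. It is non-trivial: $\Gamma$ contains the time-one maps of all Hamiltonians on $\Sigma$ with integral zero, and these do not all commute. This proves Theorems \ref{thm:kernel} and \ref{thm:closed}. The same argument with $\Gamma=\bHam(\Sigma)$ recovers the theorem of \cite{CGHS,CGHMSS1} that this group is not simple.

\section{The index bound for closed twisted forms}\label{s:index}

It remains to prove Theorem \ref{thm:index}. We use the Hodge theorem and the Riemann--Roch theorem on a compact Riemann surface; see \cite{GH}.

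Let $s$ be a section of $E^k$ and let $\alpha\in\Omega^1(S;E^k)$. Stokes' theorem for the ordinary one-form $\bar s\alpha$ gives
\begin{equation}\label{eq:stokes}
Q(\alpha,\nabla s)=i\int_S\bar s\,d^\nabla\alpha .
\end{equation}
So $\alpha$ lies in $Z_k$ if and only if it is $Q$-orthogonal to $\nabla s$ for every $s$. Since $d^\nabla\nabla s=-2\pi ik\,\omega\,s$, the same formula gives
\begin{equation}\label{eq:exact}
Q(\nabla s)=2\pi k\int_S|s|^2\,\omega\geqslant0 .
\end{equation}

Choose a complex structure on $S$ inducing the orientation of $\omega$. Forms of type $(1,0)$ are $Q$-orthogonal to forms of type $(0,1)$. As $i\,dz\wedge d\bar z=2\,dx\wedge dy$, the form $Q$ is the $L^2$ inner product on the former and its negative on the latter.

The operator $\nabla^{0,1}$ makes $E^k$ a holomorphic line bundle of degree $k$. Let $P$ be the space of forms of type $(1,0)$ in $Z_k$. These are exactly the holomorphic sections of $K_S\otimes E^k$, where $K_S$ is the canonical bundle. This bundle has degree $2g-2+k>2g-2$, so the Riemann--Roch theorem gives
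\[
\dim P=k+g-1 .
\]
By \eqref{eq:stokes}, $P$ is the orthogonal complement in $\Omega^{1,0}(S;E^k)$ of the image of the elliptic operator $s\mapsto\nabla^{1,0}s$. By the Hodge theorem, every smooth form of type $(1,0)$ orthogonal to $P$ therefore equals $\nabla^{1,0}s$ for some smooth section $s$.

Now let $\alpha\in Z_k$ be $Q$-orthogonal to $P$. Its $(1,0)$ part is orthogonal to $P$ as well, so there is a section $s$ such that $\alpha-\nabla s$ has type $(0,1)$. Using \eqref{eq:stokes} and \eqref{eq:exact}, we find
\[
0\geqslant Q(\alpha-\nabla s)=Q(\alpha)+Q(\nabla s)\geqslant Q(\alpha).
\]
A subspace of $Z_k$ of dimension greater than $\dim P$ contains a non-zero form orthogonal to $P$, so $Q$ is not positive definite on it. This proves Theorem \ref{thm:index}.

\end{document}
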